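\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}

\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\MA}{{\rm MA}}
\newcommand{\Ent}{{\rm Ent}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}

\begin{document}

\title[Sharp conditions for the partial $C^0$-estimate]{Bergman kernels on Fano manifolds: sharp conditions for the partial $C^0$-estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give lower bounds of Bergman kernels on Fano manifolds of dimension $n\ge2$, assuming no lower bound of curvature and no bound of diameter or Sobolev constant. For K\"ahler metrics in $2\pi c_1(M)$, the partial $C^0$-estimate holds if the negative part of the Ricci potential is bounded in $L^n$. It also holds if the scalar curvature, whose average is $n$, is at most a constant $\Lambda<n+1$, up to an error which is small in $L^n$. The exponent $n$ and the threshold $n+1$ are optimal. The method applies to other polarizations, and gives the estimate for constant scalar curvature metrics in an explicit cone of classes. The theorem of Jiang-Wang-Zhu on almost K\"ahler-Ricci solitons is a special case of our results.
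\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $L$ be an ample line bundle on a compact complex manifold $M$ of dimension $n\ge2$, and let $h$ be a Hermitian metric on $L$ whose curvature is a K\"ahler form $\omega\in2\pi c_1(L)$. The metric $h$ and the volume form $\omega^n/n!$ define an $L^2$-norm on $H^0(M,L^l)$. If $\{s_i\}$ is an orthonormal basis, the Bergman kernel is
\begin{align}\label{bergman}
\rho_l(M,\omega)(x)=\sum_i|s_i|_h^2(x)=\sup_{s\ne0}\frac{|s|^2_h(x)}{\|s\|^2_{L^2}}.
\end{align}
A family of such metrics satisfies the \emph{partial $C^0$-estimate} if, for some $l$, the functions $\rho_l$ have a common positive lower bound.

Tian conjectured this estimate for $L=K_M^{-1}$ under a positive lower bound of the Ricci curvature \cite{T2}, and proved it for K\"ahler-Einstein surfaces \cite{T1}. The K\"ahler-Einstein case in all dimensions is due to Donaldson-Sun \cite{DS} and Tian \cite{T3}. It was extended to K\"ahler-Ricci solitons by Phong-Song-Sturm \cite{PSS}, to the continuity method by Sz\'ekelyhidi \cite{Sz}, and to sequences of almost K\"ahler-Einstein metrics and almost K\"ahler-Ricci solitons by Jiang-Wang-Zhu \cite[Theorem 1.3]{JWZ}. Tian's conjecture was proved by Jiang \cite{Ji} for $n\le3$ and by Chen-Wang \cite{CW} in general. For arbitrary polarizations one has the following theorem, which we shall use.

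\begin{theo}[Liu-Sz\'ekelyhidi {\cite[Theorem 1.2]{LS}}]\label{LS}
Given $n,d,v>0$, there are an integer $l_0$ and $c_0>0$ with the following property. If $\Ric(\omega)>-\omega$, ${\rm diam}(M,\omega)<d$ and ${\rm vol}(M,\omega)>v$, then for each $x\in M$ there is $s\in H^0(M,L^{l_0})$ with $\|s\|_{L^2}=1$ and $|s|_h(x)>c_0$.
\end{theo}

K. Zhang \cite{Zh} deduced the estimate on Fano manifolds from a lower bound of the scalar curvature together with bounds of the volume and of the Sobolev-Poincar\'e constant. This is the closest earlier result to ours. More recently, Guo-Song-Sturm \cite{GSS} treated singular spaces with bounded Ricci curvature and diameter. For constant scalar curvature K\"ahler (cscK) metrics, J. Zhang and K. Zhou \cite{ZZ} proved algebraic convergence of non-collapsed polarized surfaces, and left the partial $C^0$-estimate for them as an open question.

In this paper we remove both the lower curvature bound and the non-collapsing assumption. We write $R=\tr_\omega\Ric(\omega)$ and $\Delta=\tr_\omega\ddb$. The norms $\|\cdot\|_p$ are taken with respect to the probability measure $\nu=\omega^n/\int_M\omega^n$, and $u_\pm=\max\{\pm u,0\}$. Our first theorem needs only an upper bound of $R$.

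\begin{theo}\label{main-scalar}
Let $\sigma>0$ and $\Lambda<(n+1)\sigma$. There are $\delta,C>0$ and an integer $l_0$, depending only on $n,\sigma,\Lambda$, with the following property. If $-K_M-\sigma L$ is nef and $\omega\in2\pi c_1(L)$ satisfies
$$\|(R-\Lambda)_+\|_n\le\delta,$$
then $\rho_{ll_0}(M,\omega)\ge e^{-Cl}$ for every integer $l\ge1$.
\end{theo}

For $L=K_M^{-1}$ one takes $\sigma=1$, and $R$ has average $n$. Thus the single inequality $R\le n+1-\epsilon$ gives the partial $C^0$-estimate, with constants depending only on $n$ and $\epsilon$.

The second theorem involves no curvature bound. Suppose that $\sigma>0$ and that $\theta\ge0$ is a smooth closed $(1,1)$-form in $2\pi(c_1(M)-\sigma c_1(L))$. The Ricci potential $f$ of $\omega$, twisted by $\theta$, is defined by
\begin{align}\label{potential}
\Ric(\omega)=\sigma\omega+\theta+\ddb f,\qquad\int_Me^fd\nu=1.
\end{align}
The usual Ricci potential is the case $L=K_M^{-1}$, $\sigma=1$, $\theta=0$. We also consider the condition
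\begin{align}\label{green}
\sup_Mu\le\int_Mu\,d\nu+A\quad\text{for all smooth $u$ with }\Delta u\ge-n,
\end{align}
which follows from a lower bound of the Green function.

\begin{theo}\label{main-potential}
Given $n,\sigma,A$, there is an integer $l_0$ such that the following holds for every integer $l\ge1$.

i) If $\|f_-\|_n\le A$, then $\rho_{ll_0}(M,\omega)\ge e^{-Cl^n}$.

ii) If $\|f_-\|_p\le A$ for some $p>n$, then $\rho_{ll_0}(M,\omega)\ge e^{-Cl}$.

iii) If $\|f_-\|_1\le A$ and (\ref{green}) holds, then $\rho_{ll_0}(M,\omega)\ge e^{-Cl}$.

\noindent Here $C$ depends only on $n,\sigma,A$, and on $p$ in ii).
\end{theo}

Both theorems are sharp in every dimension.

\begin{theo}\label{sharp}
For each $n\ge2$ there are sequences of K\"ahler metrics $\omega_i\in2\pi c_1(M)$ of the following two kinds, such that $\inf_M\rho_l(M,\omega_i)\to0$ for every $l\ge1$.

i) $M=(\mathbb CP^1)^n$ and $R(\omega_i)\le n+1$.

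ii) $M=\mathbb CP^n$, $\|R(\omega_i)-n\|_n$ is bounded, and for all $1\le p<n$,
$$\|R(\omega_i)-n\|_p+\|(f_{\omega_i})_-\|_p\to0.$$
\end{theo}

So for anti-canonically polarized Fano manifolds of dimension $n\ge2$, the condition $R\le\Lambda$ implies the partial $C^0$-estimate if and only if $\Lambda<n+1$. A bound of $\|f_-\|_p$ implies it if and only if $p\ge n$. In Theorem \ref{main-scalar}, the exponent cannot be lowered and the smallness of $\delta$ cannot be dropped.

Theorem \ref{main-scalar} applies to cscK metrics, with no assumption on the Sobolev constant.

\begin{cor}\label{csck}
Let $\bar R=n(-K_M\cdot L^{n-1})/L^n$. Suppose that $-K_M-\sigma L$ is nef for some positive $\sigma>\bar R/(n+1)$. Then every cscK metric $\omega\in2\pi c_1(L)$ satisfies $\rho_{ll_0}(M,\omega)\ge e^{-Cl}$ for all $l\ge1$, where $l_0$ and $C$ depend only on $n,\sigma,\bar R$.
\end{cor}

Theorem \ref{main-potential} contains the earlier results mentioned above on almost solitons and on scalar curvature bounded below.

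\begin{cor}\label{old}
If $R-\tr_\omega\theta\ge-\Lambda$ and (\ref{green}) holds, then $\rho_{ll_0}(M,\omega)\ge e^{-Cl}$ for all $l\ge1$, where $l_0$ and $C$ depend only on $n,\sigma,\Lambda,A$.
\end{cor}

The Sobolev-Poincar\'e inequality assumed in \cite{Zh} gives (\ref{green}) by Moser iteration, so Corollary \ref{old} is essentially Zhang's theorem. The metrics in \cite[Theorem 1.3]{JWZ} have scalar curvatures and Green functions bounded below (see Sections 6 and 7 there), so that theorem also follows.

We now describe the method and its sources. As in \cite{Zh}, we solve $\Ric(\omega')=\sigma\omega+\theta$, apply Theorem \ref{LS} to $\omega'$, and compare the potentials. The difficulty is that we have neither a Sobolev inequality nor a fixed background metric. We replace them by an exponential tail estimate for the measure $e^f\nu$, which follows from Berndtsson's convexity theorem and a bound of the entropy $-\int_Mf\,d\nu$. The truncation used for it comes from Berndtsson's proof of the openness conjecture \cite{Be2}, and convexity was used for Moser-Trudinger inequalities in \cite{BB1}. The comparison arguments follow ideas of Ko\l odziej \cite{K1}, Chen-Cheng \cite{CC}, Guo-Phong-Tong \cite{GPT} and Guedj-Lu \cite{GL}. For related estimates with a fixed background, see also \cite{DGL} and \cite[Lemma 2.4]{LW}.

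For Theorem \ref{main-scalar}, the main step is to bound the entropy. For instance, we prove that
\begin{align}\label{entropy-intro}
\omega\in2\pi c_1(M),\quad R\le n+1-\epsilon\quad\Longrightarrow\quad-\int_Mf\,d\nu\le\log\frac1\epsilon .
\end{align}
This comes from the slope inequality for the $K$-energy \cite{BB2}, tested on the solutions of an obstacle problem. The same slope inequality is used for positive scalar curvature in \cite{Sh}. The threshold $n+1$ has appeared before in the comparison of extremal metrics with Mabuchi solitons \cite{ALN}. The positivity of $-K_M-\frac{\bar R}{n+1}L$ appears in Dervan's criterion for $K$-stability \cite{De}.

The paper is organized as follows. Section 2 contains the estimates derived from the Ricci potential, and in Section 3 we construct the holomorphic sections. Theorem \ref{main-potential} and Corollary \ref{old} are proved in Section 4. Theorem \ref{main-scalar} and Corollary \ref{csck} are proved in Sections 5 and 6, and Theorem \ref{sharp} in Section 7. Section 8 states what remains open.

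\section{Estimates from the Ricci potential}

In Sections 2--6 we write $\omega$ for the rescaled form $\sigma\omega$, except in the symbol $\rho_l(M,\omega)$, which keeps its meaning (\ref{bergman}). The rescaling changes neither $f$ nor $\nu$. Put
$$V=\int_M\omega^n,\qquad\mu=e^f\nu,\qquad\Ent(\omega)=-\int_Mf\,d\nu.$$
Then $\mu$ is a probability volume form, and (\ref{potential}) becomes
\begin{align}\label{ric-mu}
\Ric(\mu)=\omega+\theta\ge\omega.
\end{align}
Jensen's inequality and $\int_Mf_+d\nu\le1$ give
\begin{align}\label{ent-l1}
0\le\Ent(\omega)\le\|f_-\|_1\le\Ent(\omega)+1.
\end{align}
Let $\cH$ be the set of smooth functions $\psi$ with $\omega_\psi=\omega+\ddb\psi>0$, and write $\MA(\psi)=V^{-1}\omega_\psi^n$.

For any probability volume form $\mu'$ and any bounded function $v$, Jensen's inequality also gives
\begin{align}\label{jensen}
\int_Mv\,d\nu\le\int_M\log\frac{d\nu}{d\mu'}\,d\nu+\log\int_Me^vd\mu'.
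\end{align}
Take $\mu'=\mu$ and $v=-\log\mu(K)\cdot1_K$, where $K$ is a Borel set of positive measure. We get
\begin{align}\label{transfer}
\nu(K)\log\frac1{\mu(K)}\le\Ent(\omega)+\log2.
\end{align}

Throughout this section we assume $\Ent(\omega)\le A$. We use Berndtsson's theorem \cite{Be1} in the following form.

\begin{theo}[Berndtsson]\label{berndtsson}
Let $\mu$ be a smooth volume form with $\Ric(\mu)\ge\omega$. Let $U(x,{\rm Re}\,\zeta)$ be a locally bounded function on $M\times\mathbb C$ which is plurisubharmonic with respect to the pull-back of $\omega$. Then $t\mapsto-\log\int_Me^{-U(\cdot,t)}d\mu$ is convex.
\end{theo}

\begin{lem}\label{tail}
Given $a,q>0$, there is $\kappa=\kappa(A,a,q)\in(0,1]$ with the following property. If $\chi\in\cH$, $\chi\le0$ and $\nu(\chi\ge-a)\ge q$, then
$$\mu(\chi\le-t)\le e^{-\kappa t},\quad\forall~t\ge a+1.$$
\end{lem}

\begin{proof}
By (\ref{transfer}), $\mu(\chi\ge-a)\ge q':=e^{-(A+\log2)/q}$. By Theorem \ref{berndtsson},
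$$F(t)=-\log\int_Me^{-\max\{\chi+t,0\}}d\mu$$
is convex. We have $F(0)=0$ and
$$F(a+1)\ge-\log\big(1-q'(1-e^{-1})\big)\ge q'/2.$$
Hence $F(t)\ge\kappa t$ for $t\ge a+1$, where $\kappa=q'/(2a+2)$. The integrand equals $1$ on $\{\chi\le-t\}$, so this set has $\mu$-measure at most $e^{-F(t)}$.
\end{proof}

The next lemma is an inequality of Brezis-Merle type.

\begin{lem}\label{BM}
There is $\kappa=\kappa(A)\in(0,1]$ with the following property. Let $w$ be smooth, and let $Z=\{w\ge0,~\omega-\ddb w\ge0\}$. If
\begin{align}\label{mass}
\frac1V\int_Z(\omega-\ddb w)^n\le\frac13,
\end{align}
then $\mu(w\ge t)\le e^{-\kappa t}$ for all $t\ge3$. Condition (\ref{mass}) holds if, for some continuous function $\beta\ge0$,
\begin{align}\label{mass2}
\Delta w\ge-n\beta\quad\text{and}\quad\int_{\{w\ge0\}}(1+\beta)^nd\nu\le\frac13.
\end{align}
\end{lem}

\begin{proof}
Since $Z$ is closed, there is a smooth volume form $\Omega>0$ with $\int_M\Omega\le\frac12$ and $\Omega\ge V^{-1}(\omega-\ddb w)^n$ on $Z$. By the Aubin-Yau theorem \cite{Au,Y}, there is $\chi\in\cH$ such that
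\begin{align}\label{aux}
\MA(\chi)=e^\chi(\nu+e^w\Omega).
\end{align}
At a maximum point of $\chi$ we have $\MA(\chi)\le\nu$, so $\chi\le0$.

Suppose that $\chi+w$ has a positive maximum at $x$. Then $w(x)>0$ and $0<\omega_\chi\le\omega-\ddb w$ at $x$. So $x\in Z$, and $e^{\chi+w}\Omega\le\MA(\chi)\le\Omega$ at $x$, a contradiction. Thus $\chi\le-w$.

Integrating (\ref{aux}), we now get $\int_Me^\chi d\nu\ge\frac12$. Therefore $\nu(\chi\ge-2)\ge\frac12-e^{-2}\ge\frac13$. Lemma \ref{tail} gives the estimate, because $\{w\ge t\}\subset\{\chi\le-t\}$.

Finally, if $\Delta w\ge-n\beta$, the arithmetic-geometric mean inequality gives $(\omega-\ddb w)^n\le(1+\beta)^n\omega^n$ on $Z$.
\end{proof}

\begin{prop}\label{trudinger}
Let $u$ be smooth with $\Delta u\ge-n$, and let $s$ be a number with $\nu(u>s)\le4^{-n}$.

i) If $\|f_-\|_n\le A$, then $\int_Me^{\lambda(u-s)}d\nu\le e^{C\lambda^n}$ for all $\lambda\ge1$, where $C=C(n,A)$.

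ii) If $\|f_-\|_p\le A$ with $p>n$, then $\sup_Mu\le s+C(n,p,A)$.
\end{prop}

\begin{proof}
We treat all $p\ge n$ together. For $j\ge2n$ put
$$s_j=\min\{t\,|\,\nu(u>t)\le2^{-j}\},\qquad d_j=s_{j+1}-s_j,\qquad\lambda_j=\tfrac14\,2^{j/n}\ge1.$$
Then $s_{2n}\le s$, $\nu(u\ge s_j)\ge2^{-j}$, and $s_j$ increases to $\sup_Mu$.

For $t>s_j$, the function $w=\lambda_j(u-t)$ satisfies (\ref{mass2}) with $\beta=\lambda_j$, since $(1+\lambda_j)^n2^{-j}\le2^{-n}$. Apply Lemma \ref{BM} and let $t$ decrease to $s_j$. We obtain
\begin{align}\label{level}
\mu(u\ge s_{j+1})\le e^{-\kappa\lambda_jd_j}\quad\text{whenever }\lambda_jd_j>3.
\end{align}

Fix $k>2n$. We choose disjoint Borel sets $D_j\subset\{u\ge s_{j+1}\}$ with $\nu(D_j)=2^{-j-2}$, successively for $j=k-1,k-2,\dots,2n$. This is possible because $\nu$ has no atoms, $\nu(u\ge s_{j+1})\ge2^{-j-1}$, and the sets chosen before $D_j$ have total measure less than $2^{-j-2}$. Let $e_j=(\int_{D_j}f_-^p\,d\nu)^{1/p}$, so that $\sum_je_j^p\le A^p$. By the inequalities of Jensen and H\"older,
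$$\mu(D_j)=\int_{D_j}e^fd\nu\ge2^{-j-2}\exp\big(-2^{(j+2)/p}e_j\big).$$
Comparing this with (\ref{level}), we find in all cases
$$\lambda_jd_j\le3+\kappa^{-1}\big(j+2+2^{(j+2)/p}e_j\big).$$
It follows that
\begin{align}\label{sum}
s_k\le s+C\sum_{j=2n}^{k-1}\Big(j\,2^{-j/n}+2^{-j(\frac1n-\frac1p)}e_j\Big).
\end{align}

If $p>n$, the sum is bounded independently of $k$. This proves ii).

If $p=n$, H\"older's inequality gives $\sum_je_j\le Ak^{1-1/n}$, and so $s_k\le s+Ck^{1-1/n}$. Hence
$$\int_Me^{\lambda(u-s)}d\nu\le1+\sum_{k\ge2n}2^{-k}\exp\big(C\lambda(k+1)^{1-1/n}\big).$$
By Young's inequality, $C\lambda(k+1)^{1-1/n}\le\frac14(k+1)+C'\lambda^n$. This proves i).
\end{proof}

\begin{cor}\label{alpha}
If $\|f_-\|_p\le A$ with $p>n$, then there are $\alpha,C>0$, depending only on $n,p,A$, such that
$$\int_Me^{\alpha(\sup v-v)}d\mu\le C,\quad\forall~v\in\cH.$$
\end{cor}

\begin{proof}
Apply Proposition \ref{trudinger} ii) to $u=v$ with $s=s_{2n}$. It gives $\nu(v\ge\sup v-C)\ge4^{-n}$. Now use Lemma \ref{tail} for $\chi=v-\sup v$, and take $\alpha=\kappa/2$.
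\end{proof}

\section{Estimates for holomorphic sections}

We continue to assume only that $\Ent(\omega)\le A$. By Yau's theorem \cite{Y}, there is $\psi\in\cH$ with
\begin{align}\label{CY}
\MA(\psi)=\mu,\qquad\min_M\psi=0.
\end{align}
By (\ref{ric-mu}), $\Ric(\omega_\psi)=\omega+\theta>0$.

We recall two standard facts. The first is Futaki's weighted Poincar\'e inequality (\cite{Fu}; see \cite{Zh} for the twisted case). If $\mu'$ is a probability volume form and $\omega'$ is a K\"ahler form with $\Ric(\mu')\ge\omega'$, then for Lipschitz functions $u$,
\begin{align}\label{futaki}
\int_M\Big(u-\int_Mu\,d\mu'\Big)^2d\mu'\le\int_M|\bar\partial u|^2_{\omega'}d\mu'.
\end{align}
The second is the lower bound of the Green function \cite{BM}. If $\Ric(\omega')\ge0$ and ${\rm diam}(M,\omega')\le D$, then every $\omega'$-plurisubharmonic function $v$ satisfies
\begin{align}\label{bando}
\sup_Mv\le\frac{\int_Mv\,\omega'^n}{\int_M\omega'^n}+C(n,D).
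\end{align}

\begin{prop}\label{good}
There is $C=C(n,A)$ such that
$${\rm diam}(M,\omega_\psi)\le C\quad\text{and}\quad\nu(\psi>C)\le4^{-n}.$$
\end{prop}

\begin{proof}
Step 1. We show that $\psi$ is bounded on a set of definite $\mu$-measure. Let $a(s)=\mu(\psi\le s)$. For $\lambda\ge1$ and $w=\lambda(s-\psi)$, we have
$$\omega-\ddb w=(1-\lambda)\omega+\lambda\omega_\psi\le\lambda\omega_\psi.$$
So the left side of (\ref{mass}) is at most $\lambda^na(s)$. Suppose that $a(s)\le\frac13e^{-j}$ for an integer $j\ge0$. Lemma \ref{BM}, with $\lambda=e^{j/n}$ and $t=(j+3)/\kappa$, gives
$$a\big(s-\kappa^{-1}(j+3)e^{-j/n}\big)\le e^{-j-3}\le\tfrac13e^{-j-1}.$$
By iteration, $a(s)\le\frac13$ implies $a(s-C_0)=0$, where $C_0=\kappa^{-1}\sum_{j\ge0}(j+3)e^{-j/n}$. Since $a(1)>0$, we conclude that $a(C_0+1)>\frac13$.

Step 2. We bound the diameter, adapting an argument of \cite{Zh}. Let $\mu'=e^{-\psi}\mu/\int_Me^{-\psi}d\mu$. Step 1 and $\psi\ge0$ give $\mu'\le C_1\mu$, where $C_1=3e^{C_0+1}$. Moreover $\Ric(\mu')=\omega_\psi+\theta\ge\omega_\psi$.

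Let $d_x$ be the $\omega_\psi$-distance from a point $x$, and let $r=\int_Md_x\,d\mu'$. By (\ref{futaki}) and Chebyshev's inequality, $\mu'(|d_x-r|<2)\ge\frac34$. Now $\mu$ is the normalized volume of $\omega_\psi$, which has positive Ricci curvature. So if $r>2$, the Bishop-Gromov inequality gives
$$\frac3{4C_1}\le\mu(|d_x-r|<2)\le1-\Big(\frac{r-2}{r+2}\Big)^{2n}\le\frac{8n}{r+2}.$$
Thus $r\le11nC_1$ for every $x$. Integrating ${\rm dist}(x,y)\le d_x+d_y$ against $\mu'$, we obtain ${\rm diam}(M,\omega_\psi)\le22nC_1$.

Step 3. The function $-\psi$ is $\omega_\psi$-plurisubharmonic with supremum $0$. By (\ref{bando}), $\int_M\psi\,d\mu\le C_2$, and so $\mu(\psi>s)\le C_2/s$. For $s>C_2$, (\ref{transfer}) gives
$$\nu(\psi>s)\le\frac{A+1}{\log(s/C_2)}.$$
This is at most $4^{-n}$ for a suitable $s=s(n,A)$.
\end{proof}

\begin{prop}\label{sections}
There are an integer $l_0$ and $c>0$, depending only on $n,\sigma,A$, such that
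$$\rho_{ll_0}(M,\omega)\ge c^{\,l}\Big(\int_Me^{ll_0\psi/\sigma}d\nu\Big)^{-1},\quad\forall~l\ge1.$$
\end{prop}

\begin{proof}
The Hermitian metric $h'=he^{-\psi/\sigma}$ on $L$ has curvature $\omega'=\omega_\psi/\sigma$. The metric $\omega'$ has positive Ricci curvature, and bounded diameter by Proposition \ref{good}. Its volume is $(2\pi)^nL^n/n!$. This is at least $(2\pi)^n/n!$, and it is bounded above by Bishop's inequality.

Let $l_0$ and $c_0$ be given by Theorem \ref{LS} for these bounds, and fix $x\in M$. There is $s\in H^0(M,L^{l_0})$ which has unit $L^2$-norm with respect to $(h',\omega')$ and satisfies $|s|_{h'}(x)>c_0$. The function $l_0^{-1}\log|s|^2_{h'}$ is $\omega'$-plurisubharmonic. By (\ref{bando}) and Jensen's inequality,
$$\sup_M|s|_{h'}^2\le C\int_M|s|_{h'}^2d\mu\le C'.$$
After scaling $s$, we may therefore assume that $|s|_{h'}\le1$ on $M$ and $|s|_{h'}(x)\ge c_1$, with a uniform $c_1>0$. Since $\psi\ge0$,
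$$|s^l|_h^2(x)\ge c_1^{2l}\quad\text{and}\quad|s^l|_h^2\le e^{ll_0\psi/\sigma}\ \text{on }M.$$
The proposition follows from (\ref{bergman}) and the upper bound of the volume.
\end{proof}

\section{Proof of Theorem \ref{main-potential}}

In all three cases $\Ent(\omega)\le A$, by (\ref{ent-l1}). Let $\psi$ be the solution of (\ref{CY}) and let $l_0$ be given by Proposition \ref{sections}. We have $\Delta\psi\ge-n$. By Proposition \ref{good}, $\nu(\psi>s)\le4^{-n}$ for some $s=s(n,A)$.

In case i), apply Proposition \ref{trudinger} i) with $\lambda=\max\{1,ll_0/\sigma\}$. It gives $\int_Me^{ll_0\psi/\sigma}d\nu\le e^{Cl^n}$.

In case ii), Proposition \ref{trudinger} ii) gives $\sup_M\psi\le C$.

In case iii), the rescaled metric satisfies (\ref{green}) with the constant $\sigma A$. Hence
$$\tfrac12(\sup_M\psi-s)\le\int_M(\sup_M\psi-\psi)\,d\nu\le\sigma A,$$
and again $\sup_M\psi\le C$.

In each case the theorem now follows from Proposition \ref{sections}. \qed

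\begin{proof}[Proof of Corollary \ref{old}]
The trace of (\ref{potential}) bounds $\Delta f$ from below. By (\ref{green}), $\sup_Mf\le\int_Mf\,d\nu+C$. The normalization of $f$ gives $\sup_Mf\ge0$, so $\Ent(\omega)\le C$. Now use (\ref{ent-l1}) and Theorem \ref{main-potential} iii).
\end{proof}

\section{Proof of Theorem \ref{main-scalar}--I}

In this section we bound the entropy. Decrease $\sigma$ slightly, by an amount depending only on $n,\sigma,\Lambda$, so that still $\sigma>0$ and $\Lambda<(n+1)\sigma$. Then $-K_M-\sigma L$ is ample, and a form $\theta$ as in (\ref{potential}) exists. No constant below depends on its choice.

Fix $\epsilon\in(0,1]$ with $\Lambda/\sigma\le n+1-\epsilon$. For the rescaled metric put
$$b=\big(R-(n+1-\epsilon)\big)_+.$$
The hypothesis of Theorem \ref{main-scalar} gives $\|b\|_n\le\delta/\sigma$.

\begin{prop}\label{entropy}
There is $\delta_0=\delta_0(n,\epsilon)>0$ such that $\|b\|_n\le\delta_0$ implies
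$$\Ent(\omega)\le3+2\log\frac2\epsilon.$$
If $b=0$, then $\Ent(\omega)\le\log\frac1\epsilon$.
\end{prop}

The proposition holds for any $\theta\ge0$ as in (\ref{potential}). In particular, the case $\theta=0$ gives (\ref{entropy-intro}).

For a bounded $\omega$-plurisubharmonic function $\psi$, set
$$E(\psi)=\frac1{(n+1)V}\sum_{j=0}^n\int_M\psi\,\omega_\psi^j\wedge\omega^{n-j},\qquad\cL(\psi)=-\log\int_Me^{-\psi}d\mu,$$
and $\mu_\psi=e^{\cL(\psi)-\psi}\mu$. If $\psi\in\cH$, then $f_\psi=\log(\mu_\psi/\MA(\psi))$ is the Ricci potential of $\omega_\psi$ twisted by $\theta$. So $\mu_\psi$ plays for $\omega_\psi$ the role that $\mu$ plays for $\omega$. If $\psi\ge0$, then $\cL(\psi)\ge0$, and all terms in $E(\psi)$ are nonnegative. Hence
\begin{align}\label{E-bound}
\int_M\psi\,d\nu+\frac1V\int_M\psi\,\omega_\psi\wedge\omega^{n-1}\le(n+1)E(\psi)\quad\text{for }\psi\ge0.
\end{align}

\begin{lem}\label{slope}
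If $\psi\in\cH$ and $\psi\ge0$, then
\begin{align}\label{slope-ineq}
\Ent(\omega)+\epsilon E(\psi)\le\cL(\psi)+\Ent(\omega_\psi)+\int_M\psi\,b\,d\nu.
\end{align}
\end{lem}

\begin{proof}
Let $\bar\theta=\int_M\tr_\omega\theta\,d\nu$, so that the average of $R$ is $n+\bar\theta$. The $K$-energy $\cM$ is defined by $\cM(0)=0$ and the first variation $\int_M\dot\psi\,(n+\bar\theta-R(\omega_\psi))\MA(\psi)$. Put
$$E_\theta(\psi)=\frac1V\sum_{j=0}^{n-1}\int_M\psi\,\theta\wedge\omega_\psi^j\wedge\omega^{n-1-j}.$$
Its first variation is $\int_M\dot\psi\,\tr_{\omega_\psi}\theta\,\MA(\psi)$. The functional
$$\Ent(\omega_\psi)+\cL(\psi)=\int_M\Big(\log\frac{\MA(\psi)}\mu+\psi\Big)\MA(\psi)$$
has first variation $\int_M\dot\psi\,(n+1-R(\omega_\psi)+\tr_{\omega_\psi}\theta)\MA(\psi)$, by (\ref{ric-mu}). This gives the Chen-Tian formula
\begin{align}\label{chen-tian}
\cM(\psi)=\Ent(\omega_\psi)-\Ent(\omega)+\cL(\psi)+(\bar\theta-1)E(\psi)-E_\theta(\psi).
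\end{align}

Let $u_t$, $0\le t\le1$, be the weak geodesic from $0$ to $\psi$ \cite{Ch}, and let $\dot u$ be its right derivative at $t=0$. The constant path $0$ is a subgeodesic lying below the boundary data, so $u_t\ge0$. Also $u_t$ is convex in $t$. Hence $0\le\dot u\le\psi$. Since $E$ is affine along $u_t$, we have $\int_M\dot u\,d\nu=E(\psi)$.

The convexity of $\cM$ and the slope inequality of Berman-Berndtsson \cite[Theorem 1.1 and Lemma 3.5]{BB2} state that
$$\cM(\psi)\ge\int_M\dot u\,(n+\bar\theta-R)\,d\nu.$$
Since $n-R\ge\epsilon-1-b$, we deduce
$$\cM(\psi)\ge(\bar\theta-1+\epsilon)E(\psi)-\int_M\psi\,b\,d\nu.$$
Combine this with (\ref{chen-tian}), and note that $E_\theta(\psi)\ge0$.
\end{proof}

We apply Lemma \ref{slope} to the solutions of an obstacle problem. Let $\mathcal P$ be the set of nonnegative $\omega$-plurisubharmonic functions, all of which are bounded. For $r\ge0$ define
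$$m(r)=\inf\{\cL(\psi)\,|\,\psi\in\mathcal P,\ E(\psi)\ge r\}.$$

\begin{lem}\label{obstacle}
The function $m$ is nondecreasing and $1$-Lipschitz, with $m(0)=0$ and $m(r)\to\infty$ as $r\to\infty$. If $m$ is differentiable at $r>0$ and $m'(r)>0$, then there are $\psi_j\in\cH$ with $\psi_j\ge0$ such that
$$E(\psi_j)\to r,\qquad\cL(\psi_j)\to m(r),\qquad\liminf_{j\to\infty}\min_Mf_{\psi_j}\ge\log m'(r).$$
\end{lem}

\begin{proof}
Clearly $m$ is nondecreasing and $m(0)=0$. Adding a constant to $\psi$ adds the same constant to $E$ and to $\cL$, so $m$ is $1$-Lipschitz.

On the fixed manifold $(M,\omega)$, the integral $\int_M(\sup\psi-\psi)d\mu$ is bounded over $\mathcal P$. So as $\sup\psi\to\infty$ in $\mathcal P$, we have $\mu(\psi\le\frac12\sup\psi)\to0$ and therefore $\cL(\psi)\to\infty$. Since $E(\psi)\le\sup\psi$, this gives $m(r)\to\infty$.

It also shows that minimizing sequences for $m(r)$ are uniformly bounded. Such sequences are precompact in $L^1$, and under $L^1$-convergence $\cL$ is continuous and $E$ is upper semicontinuous. So there is a minimizer $\psi\in\mathcal P$. If $m'(r)>0$, then $E(\psi)=r$, for otherwise $m$ would be constant on $[r,E(\psi)]$.

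Let $v\ge0$ be continuous. For $t>0$, let $\psi^t$ be the largest $\omega$-plurisubharmonic function below $\psi+tv$. Then $\psi^t\ge\psi\ge0$, and so
$$\cL(\psi+tv)\ge\cL(\psi^t)\ge m(E(\psi^t)).$$
The differentiability theorem of Berman-Boucksom (see \cite[Lemma 4.2]{BBGZ}) states that $E(\psi^t)=E(\psi)+t\int_Mv\,\MA(\psi)+o(t)$. Differentiating at $t=0$, we obtain
$$\int_Mv\,d\mu_\psi\ge m'(r)\int_Mv\,\MA(\psi).$$
Thus $\MA(\psi)=k\mu_\psi$ for a function $k$ with $0\le k\le1/m'(r)$. In particular $\psi$ is continuous \cite{K1,K2}.

Choose smooth functions $k_j\to k$ in $L^1$ with $0<k_j\le1/m'(r)$, and smooth functions $\phi_j\to\psi$ uniformly. By Yau's theorem there are $\psi_j\in\cH$ with
$$\MA(\psi_j)=c_jk_je^{\cL(\psi)-\phi_j}\mu,\qquad\sup\psi_j=\sup\psi,$$
where $c_j\to1$ are normalizing constants. The densities are uniformly bounded and converge in $L^1$. So $\psi_j\to\psi$ uniformly, by Ko\l odziej's stability theorem \cite{K2}. Adding constants which tend to $0$, we may assume $\psi_j\ge0$. The functionals $E$ and $\cL$ are continuous under uniform convergence, and $f_{\psi_j}=-\log k_j+o(1)$ uniformly. The lemma follows.
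\end{proof}

\begin{proof}[Proof of Proposition \ref{entropy}]
Suppose $m'(r)>0$. Then Lemma \ref{obstacle} gives $\Ent(\omega_{\psi_j})\le-\log m'(r)+o(1)$. So Lemma \ref{slope} yields
\begin{align}\label{ode}
\Ent(\omega)+\epsilon r\le m(r)-\log m'(r)+\limsup_{j\to\infty}\int_M\psi_j\,b\,d\nu.
\end{align}

Step 1. We first use a crude bound of the last term. Let $\eta=\|b\|_n$ and assume $(n+1)\eta\le\epsilon/4$. There is a constant $B$, depending on $(M,\omega)$, such that $\sup\psi\le\int_M\psi\,d\nu+B$ on $\cH$. By (\ref{E-bound}), the last term of (\ref{ode}) is at most $\eta((n+1)r+B)$. Put $\epsilon'=\epsilon-(n+1)\eta\ge\frac34\epsilon$. Then
$$m'(r)e^{-m(r)}\le e^{\eta B-\Ent(\omega)}e^{-\epsilon'r}$$
for almost every $r$; this is trivial where $m'(r)=0$. Integrating from $r$ to $\infty$, we get
\begin{align}\label{m-growth}
m(r)\ge\epsilon'r+\Ent(\omega)+\log\epsilon'-\eta B.
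\end{align}
If $b=0$, the case $r=0$ reads $\Ent(\omega)\le\log\frac1\epsilon$, as claimed.

In general, (\ref{m-growth}) shows that $m(r)-\frac\epsilon2r\to\infty$. So this function attains its minimum, which is nonpositive, at some $r_0\ge0$. Then $m(r_0+1)-m(r_0)\ge\frac\epsilon2$. Hence there is $r\in(r_0,r_0+1)$ at which $m$ is differentiable and
\begin{align}\label{choice}
m'(r)\ge\frac\epsilon2,\qquad m(r)\le\frac\epsilon2r+1.
\end{align}
The constant $B$ plays no further role.

Step 2. Fix this $r$, and write $\psi=\psi_j$ with $j$ so large that $f_\psi\ge\log\frac\epsilon4$. Apply Corollary \ref{alpha} to the metric $\omega_\psi$ with $p=n+1$. It gives $\alpha,C>0$, depending only on $n$ and $\epsilon$, such that
\begin{align}\label{alpha-psi}
\int_Me^{\alpha(\psi-v)}d\mu_\psi\le C\quad\text{for all $v\in\cH$ with }\sup_M(v-\psi)=0.
\end{align}

Suppose $\|b\|_n\le\delta_0$. Choose a smooth positive function $\tilde b\ge b$ with $\|\tilde b\|_n=2\delta_0$. By Yau's theorem there is $v\in\cH$ with
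$$\omega_v^n=\Big(\frac{\tilde b}{2\delta_0}\Big)^n\omega^n,\qquad\sup_M(v-\psi)=0.$$
The arithmetic-geometric mean inequality gives $\omega_v\wedge\omega^{n-1}\ge\frac b{2\delta_0}\omega^n$. We integrate by parts and use (\ref{E-bound}) and $v-\psi\le0$:
\begin{align*}
\frac1{2\delta_0}\int_M\psi\,b\,d\nu&\le\frac1V\int_M\psi\,\omega_v\wedge\omega^{n-1}\\
&=\frac1V\int_M\psi\,\omega_\psi\wedge\omega^{n-1}+\frac1V\int_M(v-\psi)(\omega_\psi-\omega)\wedge\omega^{n-1}\\
&\le(n+1)E(\psi)+\int_M(\psi-v)\,d\nu.
\end{align*}
Next, $\log(d\nu/d\mu_\psi)=-f+\psi-\cL(\psi)\le-f+\psi$. So (\ref{jensen}), (\ref{alpha-psi}) and (\ref{E-bound}) give
$$\alpha\int_M(\psi-v)\,d\nu\le\Ent(\omega)+(n+1)E(\psi)+\log C.$$
Therefore, with $C_1=C_1(n,\epsilon)$,
$$\limsup_{j\to\infty}\int_M\psi_j\,b\,d\nu\le C_1\delta_0\big(1+\Ent(\omega)+r\big).$$

Choose $\delta_0$ so that $(n+1)\delta_0\le\epsilon/4$ and $C_1\delta_0\le\epsilon/2$. By (\ref{ode}) and (\ref{choice}),
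$$\Ent(\omega)+\epsilon r\le\frac\epsilon2r+1+\log\frac2\epsilon+\frac\epsilon2\big(1+\Ent(\omega)+r\big).$$
The terms containing $r$ cancel. Since $\epsilon\le1$, the proposition follows.
\end{proof}

\section{Proof of Theorem \ref{main-scalar}--II}

It remains to improve the entropy bound to a bound of $\|f_-\|_{n+1}$. Let $A=3+2\log\frac2\epsilon$, and let $\kappa=\kappa(A)$ be the constant in Lemma \ref{BM}. We take
$$\delta=\sigma\min\{\delta_0,\kappa/8\}.$$
Then $\|b\|_n\le\kappa/8$, and $\Ent(\omega)\le A$ by Proposition \ref{entropy}.

Put $\lambda=2/\kappa$ and $w=\lambda(-f-s)$, where $s>0$ will be chosen below. Since
$$\Delta f=R-n-\tr_\omega\theta\le1+b,$$
we have $\Delta w\ge-n\beta$ with $\beta=\lambda(1+b)$. By Minkowski's inequality and (\ref{ent-l1}),
\begin{align*}
\Big(\int_{\{w\ge0\}}(1+\beta)^nd\nu\Big)^{1/n}&\le(1+\lambda)\,\nu(f_-\ge s)^{1/n}+\lambda\|b\|_n\\
&\le(1+\lambda)\Big(\frac{A+1}s\Big)^{1/n}+\frac14.
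\end{align*}
Choose $s=s(n,\epsilon)$ so that the right side is at most $\frac12$. Then (\ref{mass2}) holds, and Lemma \ref{BM} gives
$$\mu(-f\ge s+t)\le e^{-2t},\quad\forall~t\ge2.$$
As $\nu=e^{-f}\mu$, it follows that
$$\nu(s+t\le-f<s+t+1)\le e^{s+1-t},\quad\forall~t\ge2.$$
Hence $\|f_-\|_{n+1}\le C(n,\epsilon)$. Theorem \ref{main-scalar} now follows from Theorem \ref{main-potential} ii). \qed

\begin{proof}[Proof of Corollary \ref{csck}]
A cscK metric in $2\pi c_1(L)$ has $R\equiv\bar R$. Apply Theorem \ref{main-scalar} with $\Lambda=\bar R$.
\end{proof}

\section{Proof of Theorem \ref{sharp}}

In this section $L=K_M^{-1}$. Both examples contain a long thin neck. On the neck there is a point where every section in an orthogonal basis is much smaller than its $L^2$-norm.

\subsection{The threshold $n+1$}
It suffices to treat $n=2$. Indeed, taking the product with a round $\mathbb CP^1$ increases $R$ by $1$ and multiplies $\rho_l$ by a constant.

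Fix a smooth even function $\gamma$ with $\gamma(t)=|t|$ for $|t|\ge1$ and $\gamma''>0$ on $(-1,1)$. Then $|\gamma'|\le1$, $\gamma(0)>0$ and $|t|\le\gamma(t)\le\max\{|t|,1\}$. For $0<\eta<\frac12$ and $\tau\in[-1,1]$ put
$$B(\tau)=\eta\gamma(\tau/\eta)-\tau^2,\qquad q(\tau)=1-\tfrac\eta2\gamma(2\tau/\eta).$$
The function $B$ is positive on $(-1,1)$.

Let $y_i=\log|z_i|^2$ on $\mathbb CP^1\times\mathbb CP^1$. Define functions $\tau,\ell,k$ of $y_2$ by
$$\tau'=B(\tau),\quad\tau(0)=0,\qquad\ell'=\tau,\qquad k'=q(\tau).$$
For $|\tau|\ge\eta$ we have $B=|\tau|(1-|\tau|)$ and $q=1-|\tau|$. So where $\pm\tau\ge\eta$, up to additive constants,
$$\ell=\log(1+e^{\pm y_2-c}),\qquad k=y_2\mp\ell,$$
for some $c$. Thus $\ell$ is the weight of a smooth positively curved metric on $K^{-1}_{\mathbb CP^1}$ in the frame $z_2\partial_{z_2}$, and $k$ extends smoothly to $\mathbb CP^1$.

Let $a\in(0,\frac12)$ be an irrational number, and set
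$$\Phi(Y)=\log(e^Y+2+e^{-Y}),\qquad Y=y_1+ak(y_2),\qquad\varphi=\Phi(Y)+\ell(y_2).$$
Then $\varphi$ is the weight of a smooth metric on $K_M^{-1}$ in the invariant frame. Write
$$\xi=\Phi'(Y)\in(-1,1),\qquad P=\Phi''(Y)=\tfrac12(1-\xi^2),\qquad D=1+a\xi q'(\tau)\ge\tfrac12.$$
The curvature is
$$\omega=\ddb\varphi=P\sqrt{-1}\partial Y\wedge\bar\partial Y+D\,\ddb\ell.$$
The first term is semipositive and restricts to the round metric on each fibre $z_2={\rm const}$. So $\omega$ is a K\"ahler form on $M$. The determinant of the Hessian of $\varphi$ in $(y_1,y_2)$ is $PBD$, and $\nu$ pushes forward to $\frac14D\,d\xi\,d\tau$.

For a function $F(\xi,\tau)$ one computes
$$\Delta F=D^{-1}\big[(DPF_\xi)_\xi+(BF_\tau)_\tau\big].$$
Therefore
$$R=-\Delta\log(PBD)=-D^{-1}\big[(PD)_{\xi\xi}+B''+(BD_\tau/D)_\tau\big].$$
Since $(PD)_{\xi\xi}=2-3D$ and $B''=\eta^{-1}\gamma''(\tau/\eta)-2$, we get
\begin{align}\label{R-example}
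R=3-\frac1D\Big[\frac1\eta\gamma''\Big(\frac\tau\eta\Big)+\Big(\frac{a\xi Bq''}D\Big)_\tau\Big].
\end{align}
The first term in the bracket is nonnegative, and the second vanishes for $|\tau|\ge\eta/2$. For $|\tau|\le\eta/2$ we have
$$B\le\eta,\qquad|B'|\le2,\qquad|q''|\le C\eta^{-1},\qquad|q'''|\le C\eta^{-2}.$$
On this interval the second term is thus at most $Ca/\eta$ in absolute value, while the first is at least $c/\eta$. Here $c,C>0$ depend only on $\gamma$. Fix $a$ with $Ca\le c$. Then $R\le3$ for every $\eta$.

Now fix $l$ and let $\eta\to0$. The monomials $z_1^{m_1}z_2^{m_2}$, $|m_i|\le l$, form an orthogonal basis of $H^0(M,K_M^{-l})$. Let $x$ be a point with $z_1=\infty$ and $y_2=0$, so that $\xi=1$ and $\tau=0$. Only the monomials with $m_1=l$ are nonzero at $x$. For them,
$$|z_1^lz_2^{m_2}|_h^2=\Big(\frac{1+\xi}2\Big)^{2l}e^{G(y_2)},\qquad G'=m_2-l\big(\tau+aq(\tau)\big).$$

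Put $d={\rm dist}(la,\mathbb Z)>0$ and $\tau_0=d/(8l)$, and let $\eta<\tau_0/2$. For $|\tau|\le\tau_0$ we have $|G'-(m_2-la)|\le2l\tau_0$. So on this range $G'$ has a constant sign and $|G'|\ge d/2$. It follows that on one of the two sets $\{\xi\ge0,\ \tau_0/2\le\pm\tau\le\tau_0\}$,
$$G-G(0)\ge\frac d2\int_0^{\tau_0/2}\frac{d\tau}{B(\tau)}\ge\frac d2\log\frac{\tau_0}{2\eta}.$$
Both sets have $\nu$-measure at least $\tau_0/16$. Hence $\rho_l(x)\le C(l,a)\eta^{d/2}\to0$. This proves i).

\subsection{The exponent $n$}
On $\mathbb C^n\subset\mathbb CP^n$ let $y=\log|z|^2$. Consider $\omega=\ddb\varphi(y)$ with
$$\tau=\varphi'\in(0,n+1),\qquad\varphi''=\Theta(\tau).$$
The Fubini-Study metric in $2\pi c_1$ corresponds to $\Theta_0=\tau(1-\frac\tau{n+1})$. Any smooth positive $\Theta$ which equals $\Theta_0$ near both ends gives a K\"ahler metric in the same class. The measure $\nu$ pushes forward to $n(n+1)^{-n}\tau^{n-1}d\tau$, and
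\begin{align}\label{radial}
R=\frac{n(n-1)}\tau-\frac{(\tau^{n-1}\Theta)''}{\tau^{n-1}},\qquad f=ny-\varphi-\log(\tau^{n-1}\Theta)+{\rm const}.
\end{align}

Fix a smooth function $\beta_0:\mathbb R\to[0,1]$ which equals $1$ outside $(\frac12,\frac32)$, equals $(t-1)^2$ near $t=1$, and has no other zero. For small $r>0$ put
$$\eta=\frac{r^2}{\log^4r},\qquad\beta=\eta+(1-\eta)\beta_0,\qquad\Theta(\tau)=\Theta_0(\tau)\beta(\tau/r).$$
Below, $c,C>0$ are independent of $r$. The two integrals
$$T_-=\int_{r/2}^r\frac{d\tau}\Theta,\qquad T_+=\int_r^{3r/2}\frac{d\tau}\Theta$$
both lie between $cT$ and $CT$, where $T=\eta^{-1/2}=r^{-1}\log^2r$.

By (\ref{radial}), $R=n$ outside $\{r/2\le\tau\le3r/2\}$, and $|R|\le C/r$ on this set. Hence
$$\|R-n\|_p\le Cr^{\frac np-1}.$$

By (\ref{radial}) again, and because $f$ is constant when $\Theta=\Theta_0$,
$$f(\tau)=f_0-\int_\tau^{n+1}(n-t)\Big(\frac1\Theta-\frac1{\Theta_0}\Big)dt-\log\beta(\tau/r)$$
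for a constant $f_0$. In particular $f\le f_0-\log\beta$. The normalization of $f$ then gives
$$e^{-f_0}\le\int_M\beta^{-1}d\nu\le1+Cr^nT\to1.$$
Also $f=f_0$ for $\tau\ge3r/2$, and $f\ge f_0-CT$ everywhere. Thus, for $p<n$,
$$\|f_-\|_p\le o(1)+CTr^{n/p}\to0.$$

Finally fix $l$, and take $r\le1/(4l)$. The sections of $K_M^{-l}$ are the polynomials of degree at most $l(n+1)$. By $U(n)$-invariance, the homogeneous polynomials of degree $k$ contribute to $\rho_l$ the term
$$c_k\,\frac{e^{G_k}}{\int_Me^{G_k}d\nu},\qquad G_k=ky-l\varphi,$$
where $c_k$ depends only on $k$ and $n$. Note that $dG_k/dy=k-l\tau$ and $dy=d\tau/\Theta$.

Let $x$ be a point with $\tau=r$. For $k=0$ we have $G_0\ge G_0(x)+\frac12lrT_-$ on $\{\tau\le r/2\}$. For $k\ge1$ we have $G_k\ge G_k(x)+\frac12T_+$ on $\{3r/2\le\tau\le2r\}$. Both sets have $\nu$-measure at least $cr^n$. Therefore
$$\rho_l(x)\le C(l,n)\,r^{-n}e^{-c\log^2r}\to0\quad\text{as }r\to0.$$
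This proves ii). \qed

\begin{rem}
The condition $R\le n+1-\epsilon$ does not bound the scalar curvature from below. On $\mathbb CP^1$, take the rotationally symmetric metric whose profile $B$ satisfies $B(\pm1)=0$ and $B''=-\frac32+\zeta$, where $\zeta\ge0$ is an even bump function of integral $1$ supported near $0$. Its scalar curvature is $-B''\le\frac32$, and the minimum tends to $-\infty$ as the support of $\zeta$ shrinks. The products with round spheres satisfy $R\le n+\frac12$.
\end{rem}

\section{Conclusion}

For $L=K_M^{-1}$ and $n\ge2$, Theorems \ref{main-scalar}--\ref{sharp} determine exactly which constant upper bounds of the scalar curvature, and which $L^p$-bounds of $f_-$, imply the partial $C^0$-estimate. Both endpoints are settled: $p=n$ is allowed, and $\Lambda=n+1$ is not.

Three questions are left open. First, $l_0$ and $C$ are not explicit, because Theorem \ref{LS} is proved by a compactness argument. Second, we have not determined the best dependence of the lower bound on $l$. Under a lower Ricci bound and a Sobolev bound the order is $l^n$ \cite{Zh}, and our argument does not give this. Third, the proofs use the positivity of $-K_M-\sigma L$ in an essential way. So they do not decide the partial $C^0$-estimate for non-collapsed cscK metrics outside the cone of Corollary \ref{csck}.

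\end{document}
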